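\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Conjecture}{Conjecture}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\one}{\mathbf{1}}

\title[The local conjecture of Sakellaridis and Venkatesh]{On the local conjecture of Sakellaridis and Venkatesh for symplectic and orthogonal groups}
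\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 22E50, 11F70; Secondary: 43A85}

\begin{document}
\begin{abstract}
According to a conjecture of Sakellaridis and Venkatesh, the $L^2$-spectrum of a spherical variety $X$ lies in Arthur packets whose parameters come from the dual group of $X$. We prove this for every symmetric variety of a split symplectic or special orthogonal group over a $p$-adic field, the dual group being viewed inside that of the ambient group. Apart from one case for even orthogonal groups, we also determine the Arthur $\SL_2$ of $L^2(H\backslash G)$ for an arbitrary connected reductive subgroup $H$.
\end{abstract}
\maketitle

\section{Introduction}
A basic problem of harmonic analysis is to find the representations which occur in the $L^2$-space of a homogeneous space. For $p$-adic symmetric spaces, the work of Sakellaridis--Venkatesh \cite{SV} and Delorme \cite{De} reduces it to the relative discrete series, for which there is no general classification. Sakellaridis and Venkatesh proposed an answer in terms of Arthur packets. This paper concerns their conjecture for symplectic and orthogonal groups.

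We first state the conjecture. Let $F$ be a finite extension of $\Q_p$, where $p$ is any prime. Let $G$ be one of the split groups $\Sp_{2n}$, $\SO_{2n+1}$ $(n\ge1)$ or $\SO_{2n}$ $(n\ge 2)$ over $F$, and let $\hG\subset\GL_N(\C)$ be its dual group. Put $L_F=W_F\times \SL_2(\C)$. An Arthur parameter is an admissible homomorphism $\psi:L_F\times\SL_2(\C)\to\hG$ which is bounded on $W_F$. As a representation on $\C^N$ it has the form
\begin{equation}\label{decomp}
\psi=\bigoplus_{d\ge1}\phi_d\otimes S_d,
\end{equation}
where $\phi_d$ is a representation of $L_F$ and $S_d$ is the $d$-dimensional irreducible representation of $\SL_2(\C)$. Arthur \cite{Ar} attaches to $\psi$ a finite set $\Pi_\psi$ of irreducible unitary representations of $G(F)$. For $\SO_{2n}$, parameters are taken up to $\mathrm{O}_{2n}(\C)$-conjugacy, and we regard $\Pi_\psi$ as a set stable under $\mathrm{O}_{2n}(F)$.

Let $H$ be a connected reductive $F$-subgroup of $G$ and let $X=H\backslash G$. The \emph{support} of $L^2(X(F))$ is the set of irreducible unitary representations weakly contained in it. Let $\Lambda_X$ be the set of highest weights of the irreducible algebraic representations of $G$ with a non-zero $H$-fixed vector. Let $\Delta_X$ be the set of simple roots orthogonal to $\Lambda_X$, and let
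\[
\iota_X:\SL_2(\C)\longrightarrow \hG
\]
be the principal $\SL_2$ of the Levi subgroup of $\hG$ given by $\Delta_X$. When $X$ is spherical, it has a dual group, which maps to the centralizer of $\iota_X$ in $\hG$ (see \cite{SV}, \cite{KS}). We denote the image by $\hG_X$. We say that $\psi$ is \emph{$X$-distinguished} if, up to conjugacy, $\psi(L_F)\subset\hG_X$ and the restriction of $\psi$ to the last factor is $\iota_X$.

\begin{Conjecture}[Conjecture~1.3.1 in \cite{SV}]\label{conj}
If $X$ is spherical, the support of $L^2(X(F))$ is contained in the union of the packets $\Pi_\psi$ with $\psi$ $X$-distinguished.
\end{Conjecture}

Sakellaridis \cite{Sa1,Sa2} studied the unramified part of the spectrum. Gan and Gomez \cite{GG} treated many varieties of low rank by the theta correspondence. For general linear groups, there are explicit Plancherel formulas for $\GL_n(F)\backslash\GL_n(E)$ by Beuzart-Plessis \cite{BP}, for $\GL_n\times\GL_n\backslash\GL_{2n}$ by Duhamel \cite{Du} and for $\Sp_{2n}\backslash\GL_{2n}$ by Lapid and Offen \cite{LO}. Over $\mathbb R$, M\oe glin and Renard \cite{MR} treated the discrete series of classical symmetric spaces, which are known explicitly. To our knowledge, the $p$-adic conjecture was open for $\Sp_{2r}\times\Sp_{2s}\backslash\Sp_{2r+2s}$ and $\GL_n\backslash\SO_{2n}$ in arbitrary rank.

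We call $X$ \emph{symmetric} if $H$ is the identity component of the fixed group of a non-trivial $F$-involution of $G$. Our first result is the following.

\begin{theorem}\label{main}
Conjecture~\ref{conj} holds for every symmetric variety $X$ of $G$. Explicitly, every representation in the support of $L^2(X(F))$ belongs to $\Pi_\psi$ for some $\psi$ as in the following table, with $\phi$ a tempered parameter.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
X\text{ over }\overline F&\psi&\phi\text{ has values in}\\ \hline
\Sp_{2r}\times\Sp_{2s}\backslash\Sp_{2r+2s}&(\phi\otimes S_2)\oplus(\one\otimes S_{2s-2r+1})&\Sp_{2r}(\C)\\
\GL_{2r}\backslash\SO_{4r}&\phi\otimes S_2&\Sp_{2r}(\C)\\
\GL_{2r+1}\backslash\SO_{4r+2}&(\phi\otimes S_2)\oplus\one\oplus\one&\Sp_{2r}(\C)\\
\SO_r\times\SO_s\backslash\SO_{r+s},\ s-r\text{ odd}&\phi\oplus(\one\otimes S_{s-r-1})&\Sp_{2r}(\C)\\
\SO_r\times\SO_s\backslash\SO_{r+s},\ s-r>0\text{ even}&\phi\oplus(\one\otimes S_{s-r-1})&\SO_{2r+1}(\C)\\
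\SO_n\times\SO_n\backslash\SO_{2n}&\phi&\SO_{2n}(\C)\\
\GL_n\backslash\Sp_{2n}&\phi&\SO_{2n+1}(\C)
\end{array}
\]
Here $1\le r\le s$ and $S_0=0$.
\end{theorem}

The group $H$ need not be split. For instance, the first two lines include $\Sp_{2r}(E)\subset\Sp_{4r}(F)$ for a quadratic extension $E/F$, and unitary groups in $\SO_{4r}$.

\begin{Remark}
In the first three lines, the dual group of $X$ embeds in $\hG$, so that the statement is the one of \cite{SV}. In the other lines, the map to $\hG$ may have a kernel, and we do not discuss lifting $\phi$ through it. Most of these latter varieties have spherical roots of type N and are excluded from the conjecture in \cite{SV}. We also do not determine the Plancherel measure, or which members of a packet occur. These are the subject of finer conjectures in \cite[Section~16]{SV}.
\end{Remark}

Our second result does not require $X$ to be spherical. Let $C_X$ be the identity component of the centralizer of $\iota_X$ in $\hG$. Write weights as $\lambda=(\lambda_1,\dots,\lambda_n)$ in the usual way. We say that $X$ is \emph{exceptional} if $G=\SO_{2n}$ and the coordinate $\lambda_n$ vanishes identically on $\Lambda_X$, while $\lambda_{n-1}$ does not.

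\begin{theorem}\label{general}
Let $H$ be any connected reductive $F$-subgroup of $G$ such that $X=H\backslash G$ is not exceptional. Then every representation in the support of $L^2(X(F))$ belongs to $\Pi_\psi$ for an Arthur parameter $\psi$ which restricts to $\iota_X$ on the last factor and satisfies $\psi(L_F)\subset C_X$.
\end{theorem}

Clozel \cite{Cl} predicted that such a representation should have a single Arthur $\SL_2$-type. Venkatesh \cite{Ve} computed these types for several operations on general linear groups, and Lapid and Rogawski \cite{LR} studied the unramified case. Theorem~\ref{general} gives the type explicitly, for the whole spectrum. It also shows that $\psi$ is bounded on $W_F$.

\begin{Remark}
We use the endoscopic classification of Arthur \cite{Ar}, which is already needed to define $\Pi_\psi$, and its extension by Ta\"ibi \cite{Ta}. In \cite{AGIKMS}, the results left unproved in \cite{Ar} are reduced to the twisted weighted fundamental lemma. Our theorems depend on that lemma only through \cite{Ar} and \cite{Ta}, and on no other hypothesis.
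\end{Remark}

We now describe the proof. By an argument of Burger--Li--Sarnak type \cite{BLS}, the support of $L^2(X(F))$ is approximated by local components of automorphic representations with non-zero period. In this way, Sakellaridis and Venkatesh \cite[Section~16.3]{SV} relate the local conjecture to conjectural global statements. Two things must be known globally: the shape of the Arthur parameter, and the Ramanujan conjecture for its constituents.

We obtain both by taking a global form of $G$ which is compact at infinity, and an archimedean weight in general position in $\Lambda_X$. The weight bounds the Arthur $\SL_2$ from above by $\iota_X$. Distinction at a single unramified place bounds it from below by $\iota_X$. Once the $\SL_2$ is known, the cuspidal constituents are seen to be regular algebraic, so they are tempered at all finite places. Finally, we check that the resulting union of packets is closed. The two exceptional families of symmetric varieties need an additional global argument.

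The paper is arranged as follows. Section~2 fixes notation and collects the facts on Arthur packets that we need. Section~3 concerns Satake parameters of distinguished representations. In Section~4 we globalize the pair $(G,H)$ and its spectrum. In Section~5 we compute global Arthur parameters, and in Section~6 we prove the two theorems.

\section{Notation}
\subsection{Weights and partitions}
Fix an embedding $\overline F\to\C$, and write $(G_\C,H_\C)$ for the resulting complex pair. Let $B=TU$ be a Borel subgroup of $G$, $W$ the Weyl group and $\rho$ the half sum of the positive roots. We identify $X^*(T)\otimes\C=\C^n$ with the Lie algebra of the dual torus $\widehat T$. An element $\nu$ acts on $\C^N$ with eigenvalues $\pm\nu_1,\dots,\pm\nu_n$, together with $0$ if $G$ is symplectic.

Since $H$ is reductive, $X$ is affine, and a representation has an $H$-fixed vector if and only if its dual does. So $\Lambda_X$ is the set of highest weights of $\C[X]$. It is a monoid because $\C[X]$ is a domain. Hence it is Zariski dense in its complex span $\fa_X$.

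Consider the linear forms $\langle\,\cdot\,,\alpha^\vee\rangle$ for $\alpha$ simple, and $\nu\mapsto\nu_n$. We call $\lambda\in\Lambda_X$ \emph{general} if each of these forms which vanishes at $\lambda$ vanishes on all of $\fa_X$. General weights exist by Zariski density.

For a simple root $\alpha$, let $e_\alpha\in\mathrm{Lie}\,\hG$ be a root vector for $\alpha^\vee$. Let $\rho_X$ be the half sum of the positive roots in the span of $\Delta_X$. We normalize $\iota_X$ so that its nilpotent and semisimple elements are
\[
e_X=\sum_{\alpha\in\Delta_X}e_\alpha\qquad\text{and}\qquad 2\rho_X .
\]
Let $\bd_X$ be the partition of $N$ given by the Jordan blocks of $e_X$. A homomorphism $\SL_2(\C)\to\hG$ is determined by its partition, up to conjugacy under the full isometry group of $\C^N$. For a partition $\bd=(d_1,d_2,\dots)$ and $j\ge1$, put
\[
r_j(\bd)=\sum_i\max(d_i-j,0).
\]
This is the rank of the $j$-th power of a nilpotent matrix of type $\bd$.

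\subsection{Arthur packets}
The \emph{partition} of a parameter \eqref{decomp} has $\dim\phi_d$ parts equal to $d$. The space of $\phi_d$ carries a symmetric or alternating form. The centralizer of $\psi(\SL_2(\C))$ in the isometry group of $\C^N$ is the product of the isometry groups of these forms. Thus $\psi(L_F)$ lies in the identity component of the centralizer if and only if $\det\phi_d=1$ for all $d$.

The packets are stable under the $F$-automorphisms of $G$. We need two more properties.
\begin{itemize}
\item[(P1)] Let $\psi=\psi_1\oplus\psi_0\oplus\psi_1^\vee$, where $\psi_0$ is an Arthur parameter for a smaller group of the same type. Let $\pi_{\psi_1}$ be the irreducible unitary representation of the general linear group attached to $\psi_1$. Then $\Pi_\psi$ consists of the irreducible constituents of the parabolic inductions of $\pi_{\psi_1}\otimes\pi_0$ with $\pi_0\in\Pi_{\psi_0}$, and of their outer conjugates if $G=\SO_{2n}$ \cite[Sections~1.5 and 2.4]{Ar}.
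\item[(P2)] If $\pi\in\Pi_\psi$, the restriction of \eqref{decomp} to the inertia group depends only on the Bernstein component of $\pi$. Indeed, by M\oe glin \cite[Section~4.1]{Moe}, the extended cuspidal support of $\pi$ is $w\mapsto\psi(w,d_w,d_w)$, where $d_w=\mathrm{diag}(|w|^{1/2},|w|^{-1/2})$.
\end{itemize}

For a partition $\bd$ and an integer $a\ge0$, let $\Psi(\bd,a)$ be the set of Arthur parameters with partition $\bd$ such that $\det\phi_d=1$ for all $d$ and $\phi_1$ contains the trivial representation at least $a$ times. Put
\[
\Pi(\bd,a)=\bigcup_{\psi\in\Psi(\bd,a)}\Pi_\psi .
\]

\begin{lemma}\label{closed}
The set $\Pi(\bd,a)$ is closed in the unitary dual of $G(F)$.
\end{lemma}
\begin{proof}
The unitary dual is second countable. So suppose that $\pi_j\to\pi$, with $\pi_j\in\Pi_{\psi_j}$ and $\psi_j\in\Psi(\bd,a)$. We pass to subsequences freely. Bernstein components are open, so by (P2) we may assume that all $\psi_j$ have the same restriction to inertia. The irreducible summands of the $\psi_j$ then lie in finitely many classes modulo unramified twist, and each class has finitely many self-dual members.

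Remove from $\psi_j$ as many summands $\sigma\oplus\sigma^\vee$ as possible. What remains is a sum of distinct self-dual irreducible representations, for which there are finitely many possibilities. Hence we may assume that
\[
\psi_j=\psi_0\oplus\bigoplus_{i=1}^k\bigl(\sigma_i\chi_{i,j}\oplus(\sigma_i\chi_{i,j})^\vee\bigr),
\]
where $\psi_0$ and the irreducible $\sigma_i$ are fixed, and the $\chi_{i,j}$ are unitary unramified characters with limits $\chi_i$. Define $\psi$ by replacing $\chi_{i,j}$ with $\chi_i$. This changes neither the partition nor the characters $\det\phi_d$, and the multiplicity of the trivial representation cannot drop in the limit. Thus $\psi\in\Psi(\bd,a)$.

By (P1), after an outer conjugation if necessary, we may assume that $\pi_j$ is contained in the representation $I_j$ induced from $\bigotimes_i\pi_{\sigma_i\chi_{i,j}}\otimes\pi_0$, with $\pi_0\in\Pi_{\psi_0}$ fixed. Define $I$ similarly, using the $\chi_i$. Let $f\in C_c^\infty(G(F))$. In the compact picture, the operators $I_j(f)$ are matrices of fixed size which tend to $I(f)$. Therefore
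\[
\|\pi(f)\|\le\liminf_j\|\pi_j(f)\|\le\lim_j\|I_j(f)\|=\|I(f)\| .
\]
So $\pi$ is weakly contained in $I$, which is a finite sum of irreducible representations. Points of the unitary dual are closed, so $\pi$ is one of them. By (P1), $\pi\in\Pi_\psi$.
\end{proof}

\subsection{Automorphic representations of definite groups}\label{ss:aut}
Let $k$ be a totally real field with ring of adeles $\A$. Let $\bG$ be an inner form of a quasi-split symplectic or special orthogonal group over $k$. Assume that $\bG$ is compact at all real places and quasi-split at all finite places. We write $[\bG]=\bG(k)\backslash\bG(\A)$, and similarly for other groups. Let $K/k$ be the splitting field of the quasi-split inner form, and $\eta$ the corresponding character. The degree of $K/k$ is at most two, and $\bG$ is split at a finite place exactly when this place splits completely in $K$.

We use the following part of the multiplicity formula.

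\begin{theorem}[Ta\"ibi \cite{Ta}]\label{taibi}
Every automorphic representation $\pi$ of $\bG(\A)$ has a parameter $\psi=\boxplus_i\,\tau_i\boxtimes S_{d_i}$, where the $\tau_i$ are unitary self-dual cuspidal representations of $\GL_{n_i}(\A)$ and $\sum n_id_i=N$, with the following properties.
\begin{enumerate}
\item For each finite place $w$, $\pi_w$ belongs to the packet of the localization $\psi_w$.
\item For almost all $w$, the Satake parameter of $\pi_w$ acts on $\C^N$ as
\[
\bigoplus_i c(\tau_{i,w})\otimes\mathrm{diag}\bigl(q_w^{(d_i-1)/2},\dots,q_w^{(1-d_i)/2}\bigr),
\]
where $c(\tau_{i,w})$ is the Satake parameter of $\tau_{i,w}$.
\item For each real place $u$, the infinitesimal characters of $\pi_u$ and $\psi_u$ agree, up to outer automorphism for even orthogonal groups.
\end{enumerate}
\end{theorem}

In (3), the infinitesimal character of $\psi_u$ is $\mu+h/2$. Here $(e,h,f)$ is the $\mathfrak{sl}_2$-triple of $\psi_u$ in $\mathrm{Lie}\,\hG$, and $\mu\in\mathrm{Lie}\,\hG$ is a semisimple element commuting with it. We have $\C^N=\bigoplus_iM_i\otimes S_{d_i}$, and the eigenvalues of $\mu$ on $M_i$ form the infinitesimal character of $\tau_{i,u}$. We call $\tau_i$ \emph{regular} if these eigenvalues are distinct for every real $u$.

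\begin{theorem}[Clozel, Harris--Taylor, Shin, Caraiani]\label{ram}
If $\tau_i$ is regular, then it is tempered at every finite place.
\end{theorem}

Indeed, the eigenvalues of $\mu+h/2$ lie in $\frac12+\Z$ for odd orthogonal groups and in $\Z$ otherwise. So one of $\tau_i$ and $\tau_i\otimes|\det|^{1/2}$ is regular algebraic and essentially self-dual, and we apply \cite[Theorem~1.2]{Ca} in the form of the purity statement of \cite[Theorem~2.1.1]{BLGGT}.

\section{Satake parameters of distinguished representations}
\subsection{A necessary condition for distinction}
Let $q$ be the order of the residue field of $F$. For $\nu\in\C^n$, put $q^\nu=\exp(\nu\log q)\in\widehat T$, and let $|\nu|$ be the corresponding unramified character of $T(F)$.

For spherical $X$, the next proposition is due to Sakellaridis \cite{Sa1}. We give a proof for arbitrary $H$. It uses the action of the center of the enveloping algebra on $\C[X]$, as in Knop's work on invariant differential operators \cite{Kn}.

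\begin{proposition}\label{satake}
Let $\pi$ be an irreducible unramified representation of $G(F)$ with a non-zero $H(F)$-invariant linear form. Then its Satake parameter has the same eigenvalues on $\C^N$ as $q^\nu$, for some $\nu\in\rho+\fa_X$.
\end{proposition}
\begin{proof}
The representation $\pi$ is a quotient of the normalized induction of an unramified character $\chi$ of $T(F)$. So the corresponding line bundle on $B(F)\backslash G(F)$ has a non-zero $H(F)$-invariant distribution. The action of $H(F)$ is algebraic, and hence constructive. By the localization theorem of Bernstein and Zelevinsky \cite[Theorem~6.9]{BZ}, some orbit carries a non-zero invariant distribution. After conjugating $H$, we may assume that this is the orbit of the base point. With $S=B\cap H$ and $\mathfrak s=\mathrm{Lie}\,S$, this means that
\[
(\chi|\rho|)(b)=\bigl|\det\mathrm{Ad}(b)|_{\mathfrak s}\bigr|\qquad(b\in S(F)).
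\]

A maximal $F$-torus $T_S$ of $S$ embeds in $B/U=T$. Extend its character $\det\mathrm{Ad}|_{\mathfrak s}$ to $\xi\in X^*(T)$. The unramified character $\chi|\rho-\xi|$ is trivial on $T_S(F)$. So it factors through the free abelian group $X_*(T)/X_*(T_S)$, and it equals $|\nu_0|$ for some $\nu_0\in\C^n$ which vanishes on $X_*(T_S)$. Put $\nu=\nu_0+\xi-\rho$, so that $\chi=|\nu|$.

From now on we work over $\C$, and regard weights as characters of $\mathfrak b=\mathrm{Lie}\,B$. Since $\mathfrak s$ is the sum of $\mathrm{Lie}\,T_S$ and $\mathfrak s\cap\mathrm{Lie}\,U$, we have
\begin{equation}\label{trace}
(\nu+\rho)|_{\mathfrak s}=\mathrm{tr}\,\mathrm{ad}_{\mathfrak s}.
\end{equation}
It suffices to show that $\nu\in W(\rho+\fa_X)$.

Identify $X$ with $G/H$. Let $Y\simeq B/S$ be the $B$-orbit of the base point $x$, of codimension $c$ and with normal bundle $\mathcal N$. On a small analytic neighborhood of $x$, the algebraic local cohomology sheaf $\mathcal M=\mathcal H^c_{[Y]}(\mathcal O_X)$ is a left module over the differential operators on $X$. It contains $\det\mathcal N$, compatibly with the action of $\mathfrak b$.

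The fiber of $\mathcal N$ at $x$ is $\mathfrak g/(\mathfrak b+\mathfrak h)$. As $\mathfrak g$ and $\mathfrak h$ are unimodular, $\mathfrak s$ acts on its determinant by $-2\rho+\mathrm{tr}\,\mathrm{ad}_{\mathfrak s}$. By \eqref{trace}, this is the restriction of $\nu-\rho$. Hence the function $b\mapsto b^{\rho-\nu}$, defined near $1\in B$, gives a non-zero local section $m$ of $\det\mathcal N$ on which $\mathfrak b$ acts by $\nu-\rho$. Thus $m\in\mathcal M$ is a highest weight vector. If $\gamma$ is the Harish-Chandra isomorphism, then
\[
zm=\gamma(z)(\nu)\,m
\]
for every $z$ in the center of the enveloping algebra.

Suppose that $\gamma(z)$ vanishes on $\rho+\fa_X$. Then $z$ kills every irreducible constituent of $\C[X]$. Since $X$ is affine, the differential operator defined by $z$ is zero. So $z$ kills $\mathcal M$, and $\gamma(z)(\nu)=0$. Therefore every $W$-invariant polynomial which vanishes on the closed $W$-stable set $W(\rho+\fa_X)$ vanishes at $\nu$. Hence $\nu$ lies in this set.
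\end{proof}

\subsection{Decompositions into strings}
By the \emph{string} of length $d$ and center $z\in\C^\times$, we mean the set
\[
\{zq^{(d-1)/2},\,zq^{(d-3)/2},\dots,zq^{(1-d)/2}\}.
\]
The next lemma is a form of a familiar property of unlinked segments.

\begin{lemma}\label{strings}
Suppose that a finite multiset in $\C^\times$ has two decompositions into strings, with partitions $\bd$ and $\bd'$. Assume that the centers $z$ of the first satisfy $q^{-1/2}<|z|<q^{1/2}$. Then $r_j(\bd')\le r_j(\bd)$ for all $j\ge1$. If equality holds for all $j$, the two decompositions coincide.
\end{lemma}
\begin{proof}
Take two strings of the first decomposition which lie in the same coset of $q^{\Z}$. Let their lengths be $d_1\ge d_2$, and let their centers have absolute values $q^{\delta_1}$ and $q^{\delta_2}$. The numbers $(d_1-d_2)/2\pm(\delta_1-\delta_2)$ are integers greater than $-1$. So the shorter string is contained in the longer one.

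Let $m(x)$ be the multiplicity of $x$. For $j\ge0$, let $a(x,j)$ and $a'(x,j)$ count the strings containing both $x$ and $xq^j$ in the two decompositions. Since the strings of the first are nested in each coset,
\[
a(x,j)=\min\bigl(m(x),m(xq^j)\bigr)\ge a'(x,j).
\]
Summing over $x$ gives $r_j(\bd)\ge r_j(\bd')$. If all these are equalities, then $a=a'$. The number of strings with ends $x$ and $xq^j$ is
\[
a(x,j)-a(x,j+1)-a(xq^{-1},j+1)+a(xq^{-1},j+2),
\]
so the decompositions coincide.
\end{proof}

\section{Globalization}
\subsection{Globalization of the pair}
\begin{Definition}\label{model}
A \emph{definite model} of $(G,H)$ consists of a totally real field $k$, a finite place $v$ with $k_v=F$, and $k$-groups $\bH\subset\bG$ such that:
\begin{enumerate}
\item $(\bG,\bH)$ is isomorphic to $(G,H)$ over $k_v$;
\item $\bG(k_u)$ is compact for every real place $u$;
\item for every embedding $k\to\C$, the complex pair is isomorphic to $(G_\C,H_\C)$;
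\item $\bG$ is quasi-split at every finite place.
\end{enumerate}
\end{Definition}

\begin{lemma}\label{pair}
There is a pair satisfying {\rm(1)--(3)}. Any such pair becomes a definite model over a finite totally real extension in which $v$ splits completely.
\end{lemma}
\begin{proof}
We first descend the geometric pair to $\Q$. Let $H_0$ be the split $\Q$-form of $H$. The restriction to $H$ of the standard representation of $G$ has a model $V_0$ over $\Q$. Over $\overline F$, it has a non-degenerate invariant form of the required symmetry. By Zariski density it has one over $\Q$. Any two such forms are equivalent over $\overline F$ by an $H_0$-equivariant automorphism. We obtain a pair $(G_0,H_0)$ over $\Q$ of which $(G,H)$ is an $F$-form. It also has a compact real form, since a maximal compact subgroup of $H_0(\C)$ lies in one of $G_0(\C)$.

Let $A$ be the linear algebraic group of automorphisms of $G_0$ preserving $H_0$. Embed it in some $\GL_m$, and put $Y=\GL_m/A$. This is a smooth geometrically connected variety. A point of $Y$ over a field gives an $A$-torsor, and hence a form of $(G_0,H_0)$. By Hilbert's Theorem~90, all forms arise in this way. Over a local field, the orbits of $\GL_m$ on the points of $Y$ are open, so each form is given by a non-empty open set.

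Choose a totally real field $k_0$ with a place $v_0$ whose completion is $F$. By the theorem of Moret-Bailly \cite[Th\'eor\`eme~1.3]{MB}, there are a finite extension $k/k_0$, in which $v_0$ and the real places split completely, and a point of $Y(k)$ which lies in prescribed non-empty open sets at all places above these. We prescribe $(G,H)$ above $v_0$ and the compact form at the real places. This gives (1)--(3).

The group $\bG$ is quasi-split outside a finite set $\Sigma$ of finite places, and $v\notin\Sigma$. By Krasner's lemma and weak approximation, there is a totally real extension, completely split at $v$, whose completions above $\Sigma$ split $\bG$. Over this extension (4) holds as well.
\end{proof}

\subsection{Globalization of the spectrum}
Fix a definite model and a general weight $\lambda\in\Lambda_X$. For each real place $u$, choose an isomorphism as in Definition~\ref{model}~(3). Let $V_u$ be the irreducible representation of $\bG(k_u)$ of highest weight $\lambda$, and put $V_\infty=\bigotimes_uV_u$. It has a unit vector $x_\infty$ fixed by $\bH(k_\infty)$.

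Both $[\bG]$ and $[\bH]$ are compact. Let $\mathcal A$ be the set of irreducible subrepresentations $\pi$ of $L^2([\bG])$ such that $\pi_\infty\simeq V_\infty$ and
\[
\int_{[\bH]}\varphi(h)\,dh\ne0
\]
for some smooth $\varphi\in\pi$. The next proposition is a variant of the arguments of \cite{BLS}, \cite{PSP} and \cite[Section~16.3]{SV}, in which the archimedean component is kept fixed.

\begin{proposition}\label{glob}
The support of $L^2(H(F)\backslash G(F))$ is contained in the closure of $\{\pi_v:\pi\in\mathcal A\}$.
\end{proposition}
\begin{proof}
Let $f_v\in C_c^\infty(H(F)\backslash G(F))$, and let $D\subset G(F)$ be compact. For a compact open subgroup $J$ of $\bG(\A^{v,\infty})$, let $f_J$ be the characteristic function of $\bH(\A^{v,\infty})J$. Put
\[
f(g)=f_v(g_v)\,\langle g_\infty x_\infty,x_\infty\rangle\,f_J(g^{v,\infty}),\qquad
P(g)=\sum_{\gamma\in\bH(k)\backslash\bG(k)}f(\gamma g).
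\]
Choose compact sets $\Omega\subset\bH(\A)$ and $D_0\subset G(F)$ such that $\bH(\A)=\bH(k)\Omega$ and $f_v$ is supported in $H(F)D_0$. Then $f$ is supported in $\bH(k)Z_J$, where $Z_J=\Omega D_0\bG(k_\infty)J$ is compact. In particular, the sum is locally finite. For $g\in D$, unfolding gives
\begin{equation}\label{unfold}
\langle R(g)P,P\rangle=\int_{\bH(k)\backslash\bG(\A)}\overline{f(y)}\sum_{\gamma\in\bH(k)\backslash\bG(k)}f(\gamma yg)\,dy .
\end{equation}

We may take $y\in Z_J$. A coset which contributes then has a representative in the finite set $\bG(k)\cap Z_JD^{-1}Z_J^{-1}$. Let $J$ run through a decreasing basis of neighborhoods of $1$. If $\gamma$ stays in this set for all $J$, then its component at any finite place $w\ne v$ lies in $\bH(k_w)$, and so $\gamma\in\bH(k)$. Hence, for small $J$, only the trivial coset contributes to \eqref{unfold}. We get
\begin{equation}\label{coef}
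\langle R(g)P,P\rangle=c\,\langle R(g)f_v,f_v\rangle\qquad(g\in D)
\end{equation}
with a constant $c>0$.

The function $P$ has finite level and is $V_\infty$-isotypic. So it is a finite sum of non-zero smooth vectors $P_i$ in mutually orthogonal irreducible subrepresentations $\pi_i$, with $\pi_{i,\infty}\simeq V_\infty$. We have
\[
0\ne\langle P_i,P\rangle=\int_{\bH(\A)\backslash\bG(\A)}\overline{f(y)}\int_{[\bH]}P_i(hy)\,dh\,dy,
\]
so $\pi_i\in\mathcal A$. By \eqref{coef}, the diagonal matrix coefficient of $f_v$ agrees on $D$ with a finite sum of diagonal matrix coefficients of the $\pi_{i,v}$. Since $D$ is arbitrary and the vectors $f_v$ are dense, $L^2(H(F)\backslash G(F))$ is weakly contained in $\{\pi_v:\pi\in\mathcal A\}$.
\end{proof}

\section{Arthur parameters of representations with non-zero period}
We keep the notation of Section~4. Let $\pi\in\mathcal A$ have parameter $\psi=\boxplus_i\tau_i\boxtimes S_{d_i}$. Let $\bd$ be its partition, in which $d_i$ is repeated $n_i$ times, and put
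\[
\tau^{(d)}=\mathop{\boxplus}_{d_i=d}\tau_i .
\]

\begin{proposition}\label{param}
The following assertions hold.
\begin{enumerate}
\item $\bd=\bd_X$.
\item For almost all finite places $w$ which split in $K$, there is $\nu\in\rho+\fa_X$ with the following property. For every $d$, the Satake eigenvalues of $\tau^{(d)}_w$ are the eigenvalues of $q_w^{\nu-\rho_X}$ on the multiplicity space of $S_d$ in $\iota_X$.
\item The central character of $\tau^{(d)}_v$ is trivial for every $d$.
\item If $\tau_i$ is not regular, then $X$ is exceptional and $d_i=1$. Moreover, at some real place, the kernel of $\mu+h/2$ on $\C^N$ is contained in the summand $M_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with a real place $u$. After conjugating by an isometry of $\C^N$, we may assume that $\mu+h/2=\lambda+\rho$. Then $[\lambda+\rho,e]=e$. Since $\lambda$ is dominant, a root $\alpha$ satisfies $\langle\lambda+\rho,\alpha^\vee\rangle=1$ only if it is simple and orthogonal to $\lambda$. Since $\lambda$ is general, this forces $\alpha\in\Delta_X$. Therefore
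\[
e=\sum_{\alpha\in\Delta_X}c_\alpha e_\alpha\qquad(c_\alpha\in\C),
\]
and $e$ lies in the closure of the $\widehat T$-orbit of $e_X$. In particular,
\begin{equation}\label{upper}
r_j(\bd)\le r_j(\bd_X)\qquad(j\ge1).
\end{equation}

Next let $w$ be a finite place which splits in $K$, at which $\pi$ is unramified and Theorem~\ref{taibi}~(2) holds. The period gives a non-zero $\bH(k_w)$-invariant linear form on $\pi_w$. We apply Proposition~\ref{satake} over $k_w$, using Definition~\ref{model}~(3). The Satake eigenvalues of $\pi_w$ are those of
\[
t\,q_w^{\rho_X},\qquad t=q_w^{\nu-\rho_X},
\]
for some $\nu\in\rho+\fa_X$. The element $\nu-\rho_X$ is orthogonal to $\Delta_X$, so it centralizes $\iota_X$ and $t\in C_X$.

This decomposes the Satake eigenvalues into strings with partition $\bd_X$, whose centers are the eigenvalues of $t$ on the multiplicity spaces. Theorem~\ref{taibi}~(2) gives another decomposition, with partition $\bd$. Its centers are the Satake eigenvalues of the $\tau_{i,w}$. By Jacquet and Shalika \cite{JS}, their absolute values lie strictly between $q_w^{-1/2}$ and $q_w^{1/2}$. Lemma~\ref{strings} now gives the inequalities opposite to \eqref{upper}. Hence equality holds, and the two decompositions coincide. This proves (1) and (2).

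Since $t\in C_X$, its determinant on each multiplicity space is $1$. So the central character $\omega_d$ of $\tau^{(d)}$, which has order at most two, is trivial at almost all places split in $K$. By the Chebotarev density theorem, $\omega_d\in\{1,\eta\}$. As $G$ is split, $v$ splits in $K$, and (3) follows.

Finally, suppose that $\mu$ has a repeated eigenvalue $x$ on $M_i$ at the real place $u$. Then each of $x+(d_i-1)/2,\dots,x-(d_i-1)/2$ is a repeated eigenvalue of $\lambda+\rho$. But the eigenvalues of $\lambda+\rho$ on $\C^N$ are distinct unless $G=\SO_{2n}$ and $\lambda_n=0$. In that case the only repeated eigenvalue is $0$, and it has multiplicity two. Write $E_y$ for the $y$-eigenspace. We conclude that $d_i=1$, $x=0$ and $E_0\subset M_i$. In particular, $e$ kills $E_0$.

Both $e$ and $e_X$ map $E_y$ to $E_{y+1}$, and $\widehat T$ preserves these spaces. Hence
\[
\mathrm{rank}(e|_{E_y})\le\mathrm{rank}(e_X|_{E_y})
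\]
for all $y$. By (1), the sums over $y$ are equal. So $e_X$ also kills $E_0$. This implies that the simple root $\varepsilon_{n-1}-\varepsilon_n$ is not in $\Delta_X$. On the other hand, $\lambda$ is general and $\lambda_n=0$, so the last coordinate vanishes on $\Lambda_X$. Thus $X$ is exceptional, which proves (4).
\end{proof}

\section{Proof of Theorem~\ref{main} and Theorem~\ref{general}}
The set $X(F)$ is a finite union of open orbits $H'(F)\backslash G(F)$, where each $H'$ is conjugate to $H$ over $\overline F$. So it suffices to prove both theorems for $L^2(H(F)\backslash G(F))$, provided that we use only the geometric conjugacy class of $H$. By Proposition~\ref{glob} and Lemma~\ref{closed}, the support of this space is contained in $\Pi(\bd_X,a)$ as soon as
\begin{equation}\label{goal}
\psi_v\in\Psi(\bd_X,a)\quad\text{for the parameter $\psi$ of every }\pi\in\mathcal A .
\end{equation}
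It is enough to have \eqref{goal} for one definite model.

\subsection{Proof of Theorem~\ref{general}}
Let $X$ be non-exceptional. By Proposition~\ref{param}~(4), all the $\tau_i$ are regular. By Theorem~\ref{ram}, they are tempered at $v$, so $\psi_v$ is bounded on $W_F$. Parts (1) and (3) of Proposition~\ref{param} now give \eqref{goal} with $a=0$. Up to conjugacy, $\Psi(\bd_X,0)$ is the set of parameters described in the theorem. \qed

\subsection{Proof of Theorem~\ref{main}}
Over $\overline F$, an involution of $G$ is conjugation by an isometry whose square is $\pm1$. So the table in Theorem~\ref{main} lists all symmetric varieties. Its last column is $\hG_X$; see \cite{KS} and \cite[Table~1]{Na}. By the Cartan--Helgason theorem, the spaces $\fa_X$ are as follows, up to an outer automorphism in the second line. Exponents in a partition denote multiplicities.
\[
\renewcommand{\arraystretch}{1.3}
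\begin{array}{l|l|l}
H&\text{elements of }\fa_X&\bd_X\\ \hline
\Sp_{2r}\times\Sp_{2s}&(a_1,a_1,\dots,a_r,a_r,0,\dots,0)&(2^{2r},\,2s-2r+1)\\
\GL_{2r}\subset\SO_{4r}&(a_1,a_1,\dots,a_r,a_r)&(2^{2r})\\
\GL_{2r+1}\subset\SO_{4r+2}&(a_1,a_1,\dots,a_r,a_r,0)&(2^{2r},1^2)\\
\SO_r\times\SO_s,\ s-r\text{ odd}&(a_1,\dots,a_r,0,\dots,0)&(s-r-1,\,1^{2r})\\
\SO_r\times\SO_s,\ s-r>0\text{ even}&(a_1,\dots,a_r,0,\dots,0)&(s-r-1,\,1^{2r+1})\\
\SO_n\times\SO_n,\ \ \GL_n\subset\Sp_{2n}&(a_1,\dots,a_n)&(1^N)
\end{array}
\]
The exceptional cases are $H=\GL_{2r+1}\subset\SO_{4r+2}$ and $H=\SO_r\times\SO_{r+2}$. In all other cases, the partitions show that $C_X=\hG_X$, and Theorem~\ref{general} applies.

\begin{proof}[The case $\GL_{2r+1}\backslash\SO_{4r+2}$]
We must prove \eqref{goal} with $a=2$. The compact real form of $\SO_{4r+2}$ is not an inner form of the split group, so $[K:k]=2$. By Proposition~\ref{param}~(1), $\tau^{(1)}$ is an isobaric representation of $\GL_2(\A)$.

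The fixed space of $\iota_X$ is the sum of the weight spaces of $\nu\mapsto\pm\nu_n$. The last coordinate vanishes on $\rho$, on $\rho_X$ and on $\fa_X$. So Proposition~\ref{param}~(2) shows that $\tau^{(1)}_w$ has trivial Satake parameter at almost all places $w$ split in $K$. Hence, for a large finite set $\Sigma$ of places,
\[
L^\Sigma(z,\tau^{(1)})\,L^\Sigma(z,\tau^{(1)}\otimes\eta)\,\zeta_K^\Sigma(z)^{-2}
=\prod_{\substack{w\notin\Sigma\\ w\text{ inert}}}\ \prod_{\beta}\frac{1-q_w^{-2z}}{1-\beta^2q_w^{-2z}},
\]
where $\beta$ runs over the Satake eigenvalues of $\tau^{(1)}_w$. We have $|\beta|\le q_w^{1/4}$ by Gelbart and Jacquet \cite{GJ}. So the right-hand side is holomorphic and non-zero for $\mathrm{Re}\,z>3/4$.

Thus $L^\Sigma(z,\tau^{(1)})L^\Sigma(z,\tau^{(1)}\otimes\eta)$ has a double pole at $z=1$. This forces $\tau^{(1)}$ to be a sum of two characters from $\{1,\eta\}$, both of which are trivial at $v$. The remaining $\tau_i$ have $d_i=2$. They are regular by Proposition~\ref{param}~(4), and hence tempered at $v$. Together with Proposition~\ref{param}~(3), this gives \eqref{goal}.
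\end{proof}

\begin{proof}[The case $\SO_r\times\SO_{r+2}\backslash\SO_{2r+2}$]
We must prove \eqref{goal} with $a=1$. The subspace on which $\SO_{r+2}$ acts is the only irreducible $H$-subspace of dimension $r+2$ in the standard representation. So it is defined over $F$, as is its orthogonal complement. By weak approximation, we can globalize these two spaces to totally positive definite quadratic spaces $\bV_2$ and $\bV_1$, of dimensions $r+2$ and $r$. By Lemma~\ref{pair}, after enlarging $k$ we get a definite model
\[
\bG=\SO(\bV),\qquad\bH=\SO(\bV_1)\times\SO(\bV_2),\qquad\bV=\bV_1\perp\bV_2 .
\]
Let $\pi\in\mathcal A$. By Proposition~\ref{param}~(1), all $d_i$ are $1$. We show that one of the $\tau_i$ is the trivial character.

Let $\omega$ be the Weil representation of $\Sp_{2r}(\A)\times\mathrm O(\bV)(\A)$ on the Schwartz space of $\bV(\A)^r$. For $\varphi\in\pi$, consider the theta lift
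\[
\theta(\varphi,\Phi)(g)=\int_{[\bG]}\varphi(y)\sum_{x\in\bV(k)^r}\omega(g,y)\Phi(x)\,dy .
\]
Let $x_1\in\bV(k)^r$ be a basis of $\bV_1$. By Witt's theorem, $\bG(k)$ acts transitively on the $r$-tuples with the same Gram matrix as $x_1$, and the stabilizer of $x_1$ is $\SO(\bV_2)$. So the Fourier coefficient of $\theta(\varphi,\Phi)$ indexed by this matrix is
\[
\int_{\SO(\bV_2)(\A)\backslash\bG(\A)}\Phi(y^{-1}x_1)\int_{[\SO(\bV_2)]}\varphi(y'y)\,dy'\,dy .
\]
If $\varphi$ has non-zero $\bH$-period, the inner integral is not identically zero. Since the orbit of $x_1$ is closed in $\bV(\A)^r$, some $\Phi$ makes the coefficient non-zero. Hence $\pi$ has a non-zero theta lift to $\Sp_{2r}$.

By the unramified theta correspondence \cite{Ra}, the lift has Satake parameters $c'_w\in\SO_{2r+1}(\C)$ which satisfy
\[
c(\pi_w)=\eta_w(\varpi_w)c'_w\oplus1
\]
for almost all $w$, where $\varpi_w$ is a uniformizer. Every automorphic representation is a subquotient of one induced from a cuspidal representation. So \cite{Ar} gives an isobaric representation $\tau'$ of $\GL_{2r+1}(\A)$ with Satake parameters $c'_w$ for almost all $w$. By the classification theorem of Jacquet and Shalika \cite{JS},
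\[
\boxplus_i\tau_i\simeq(\tau'\otimes\eta)\boxplus\one .
\]
Thus some $\tau_{i_0}$ is trivial.

At every real place, the line $M_{i_0}$ lies in the kernel of $\mu+h/2$. So this kernel is not contained in any other $M_i$. By Proposition~\ref{param}~(4), all the $\tau_i$ are regular, and hence tempered at $v$. Together with Proposition~\ref{param}~(3), this gives \eqref{goal}, and the proof of Theorem~\ref{main} is complete.
\end{proof}

\end{document}
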